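\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\Exp}[1]{\langle #1\rangle}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vno}{\varnothing}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}\ }

\title{Sharp asymptotics of the critical 1-spin expectation\\ for Ising ferromagnets in high dimensions}
\author{Claude}
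\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact first-order asymptotics of the critical Ising magnetization in a large domain of $\Zd$, $d>4$, with plus boundary condition. The coupling may be any symmetric finite-range coupling whose critical 2-spin expectation is of order $|x|^{2-d}$. After rescaling, the magnetization converges to the solution of $\Delta U=U^3$ that blows up on the boundary. For the nearest-neighbor model in every dimension $d\ge5$, it follows unconditionally that the 1-spin expectation at the center of a ball of radius $r$ is asymptotic to a constant times $1/r$, and we identify the constant. Previously this quantity was known only up to bounded factors, and only for the nearest-neighbor model.
\end{abstract}

\section{Introduction}
Surround a ball of radius $r$ by plus spins, and let $\Exp{\sigma_o}_r^+$ be the expectation of the central spin in the critical Ising ferromagnet. Its power-law decay defines the 1-arm exponent $\rho$. Handa, Heydenreich and Sakai \cite{hhs} gave the bound $\rho\le1$ in dimensions $d>4$, for finite-range couplings whose critical 2-spin expectation is of order $|x|^{2-d}$, and asked for the matching bound. For the nearest-neighbor model, van Engelenburg, Garban, Panis and Severo \cite{egps} have since proved that $c/r\le\Exp{\sigma_o}_r^+\le C/r$ when $d>4$. To our knowledge, these are the best bounds available.

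In this paper, we determine $\Exp{\sigma_o}_r^+$ up to a factor $1+o(1)$, under the hypotheses of \cite{hhs} and no others. We also obtain the whole magnetization profile in any bounded convex domain. We begin with the definitions.

\subsection{The model}
Throughout, $d>4$. The coupling $J_{x,y}\ge0$ is translation-invariant and $\Zd$-symmetric, and it vanishes if $x=y$ or $\|x-y\|_\infty>r_0$. We write $|J|=\sum_xJ_{o,x}$ and
\[
V_r=\{x\in\Zd:|x|\le r\},\qquad Q_r=\{x\in\Zd:\|x\|_\infty\le r\}.
\]
Given an inverse temperature $\beta$ and a field $h:\Zd\to[0,\infty]$, a spin configuration in a finite volume has weight
\[
\exp\bigg(\beta\sum_{\{x,y\}}J_{x,y}\sigma_x\sigma_y+\sum_xh_x\sigma_x\bigg),
\]
where $h_x=\infty$ means that $\sigma_x=+1$. By Griffiths' inequalities, the expectation of $\sigma_B=\prod_{b\in B}\sigma_b$ increases with the volume. Its limit $\Exp{\sigma_B}^h_\beta$ is nondecreasing and left-continuous in $\beta$. Let
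\[
G_\beta(x,y)=G_\beta(y-x)=\Exp{\sigma_x\sigma_y}^0_\beta,\qquad\chi(\beta)=\sum_xG_\beta(x).
\]
The critical point is $\bc=\sup\{\beta:\chi(\beta)<\infty\}$ \cite{abf}, and we put $G=G_{\bc}$. For a bounded set $\Lambda$, we denote by $\Exp{\cdot}^+_\Lambda$ the state at $\bc$ with $h=0$ on $\Lambda$ and $h=\infty$ elsewhere, and we abbreviate $\Exp{\cdot}^+_{V_r}$ to $\Exp{\cdot}^+_r$.

As in \cite{hhs}, we assume
\begin{equation}\label{H}
G(x)\asymp|x|^{2-d}\quad\text{as }|x|\uparrow\infty,
\end{equation}
where $\asymp$ means that the ratio of the two sides stays between two positive constants. For the nearest-neighbor model, \eqref{H} holds in all dimensions $d>4$: the upper bound comes from the infrared bound, and the lower bound is due to Duminil-Copin and Panis \cite{dp}. For sufficiently spread-out models with $d>4$, the lace expansion \cite{s07,s22} shows that $|x|^{d-2}G(x)$ has a positive finite limit.

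\subsection{The main result}
Let $D\subset\Rd$ be a bounded convex open set containing the origin. There is a unique positive solution $U_D$ of
\begin{equation}\label{pde}
\Delta U=U^3\ \text{ in }D,\qquad U(x)\to\infty\ \text{ as }x\to\partial D.
\end{equation}
For smooth domains, existence goes back to Keller and Osserman \cite{k,o}. In general, one takes the decreasing limit along a smooth exhaustion; it blows up because it dominates the solution $\sqrt2/\mathrm{dist}(\cdot,H)$ for every supporting hyperplane $H$. Uniqueness follows from scaling and the comparison principle, and
\begin{equation}\label{scal}
U_{tD}(x)=t^{-1}U_D(x/t).
\end{equation}
Let $s_d=U_D(0)$ when $D$ is the unit ball. Equivalently, $s_d$ is the blow-up point of the solution of $y''+\frac{d-1}{s}y'=y^3$ with $y(0)=1$ and $y'(0)=0$. Finally, let
\[
a_r=2(d-2)\sum_{x\in V_r}G(x),
\]
so that $a_r\asymp r^2$ by \eqref{H}.

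\begin{thm}\label{thm:main}
Let $d>4$, and let $J$ be a translation-invariant, $\Zd$-symmetric, finite-range ferromagnetic coupling satisfying \eqref{H}. Then the limit over constant fields
\begin{equation}\label{lambda}
\lambda=\lim_{h\downarrow0}\frac{h}{(\Exp{\sigma_o}^h_{\bc})^3}
\end{equation}
exists in $(0,\infty)$. For every bounded convex open set $D\ni0$,
\begin{equation}\label{main}
\lim_{r\to\infty}\sqrt{\lambda a_r}\,\Exp{\sigma_{\lfloor rx\rfloor}}^+_{rD}=U_D(x),
\end{equation}
locally uniformly in $x\in D$. In particular, $\Exp{\sigma_o}_r^+\sim s_d/\sqrt{\lambda a_r}\asymp r^{-1}$ and $\rho=1$.
\end{thm}

For the two families mentioned above, the normalization is a pure power.

\begin{thm}\label{thm:nn}
For the nearest-neighbor model in any dimension $d\ge5$, and for the sufficiently spread-out models of \cite{s07} in any dimension $d\ge5$, the limit $A=\lim_{r\to\infty}a_r/r^2$ exists in $(0,\infty)$, and
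\[
\lim_{r\to\infty}r\,\Exp{\sigma_o}_r^+=\frac{s_d}{\sqrt{\lambda A}}.
\]
\end{thm}

Thus the 1-arm amplitude is determined by the amplitudes of the 2-spin expectation and of the critical isotherm, through a number $s_d$ that depends only on the dimension.

\subsection{Comparison with percolation and outline of the proof}
For high-dimensional percolation, Kozma and Nachmias \cite{kn} proved that the 1-arm probability is of order $r^{-2}$. Sharp asymptotics were obtained recently in \cite{bh,ccfk}, through convergence to super-Brownian motion. The constant there comes from the analogue of \eqref{pde} with a quadratic nonlinearity.

We do not construct a scaling limit of clusters, and instead derive the equation directly. The starting point is an exact identity (Proposition~\ref{prp:id}) that writes the magnetization $m$ as $G*\tanh h$ minus a sum over self-avoiding paths, each carrying a factor of order at most $m^3$. For slowly varying fields, we show that this factor is governed by a bounded piece of the path. The identity then becomes
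\[
m\approx G*(h-\lambda m^3).
\]
It remains to show that $G$ acts on large scales as an inverse Laplacian, and that the plus boundary condition can be replaced by a slowly varying field. Both facts follow from an inequality of Simon--Lieb type at distance $(\bc-\beta)^{-1/2}$ (Proposition~\ref{prp:screen}). Such an inequality is known for the nearest-neighbor model \cite{dp}. We deduce it from \eqref{H} alone; see \cite{ps} for a result of this kind for percolation.

\subsection{Further discussion}
\begin{enumerate}
\item\emph{What remains open for $d>4$.}
We do not prove \eqref{H} for every finite-range coupling. Nor do we prove that \eqref{H} by itself forces $a_r/r^2$ to converge. This is why Theorem~\ref{thm:main} is normalized by $a_r$. Reflection positivity is used only for the nearest-neighbor case of Theorem~\ref{thm:nn}.
\item\emph{The constant $\lambda$.}
Aizenman and Fern\'andez \cite{af} showed that $\Exp{\sigma_o}^h_{\bc}\asymp h^{1/3}$ for the nearest-neighbor model with $d>4$, and \eqref{lambda} sharpens this. The proof also gives the Landau equation of state \eqref{eos} for $\beta<\bc$, and identifies $\lambda$ with the renormalized four-point coupling; see \eqref{u4}.
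\item\emph{Four dimensions.}
Our proof needs $\sum_xG(x)^2<\infty$. For $d=4$, the effective value of $\lambda$ at scale $r$ is expected to be of order $1/\log r$. Formula \eqref{main} then suggests that $\Exp{\sigma_o}_r^+$ is of order $\sqrt{\log r}/r$. This is only a heuristic; the bounds proved in \cite{egps} are $c/r$ and $C(\log r)^{5/2}/r$.
\end{enumerate}

Section~\ref{ss:rc} collects the tools, and Section~\ref{ss:id} proves the exact identity. Sections~\ref{ss:local} and~\ref{ss:const} analyze it for slowly varying fields. Section~\ref{ss:screen} treats the 2-spin expectation, and Section~\ref{ss:proof} completes the proofs of both theorems.

\section{Proof of the results}
We assume \eqref{H} from now on. By Griffiths' inequality, it implies that $G(x)\asymp(1+|x|)^{2-d}$ on all of $\Zd$; in particular, the bonds with $J_{x,y}>0$ connect $\Zd$. We always take $\beta\le\bc$ and usually omit it from the notation. We write $m(x)=m^h(x)=\Exp{\sigma_x}^h$, and a semicolon denotes a covariance. A subscript $K$, as in $\Exp{\cdot}^h_K$ or $m_K$, means that the vertices of $K$ are \emph{deleted}. A deleted spin is set to $0$.

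\subsection{The random-current representation}\label{ss:rc}
Consider a ferromagnet on a finite graph, and regard a finite field $h\ge0$ as a coupling to a ghost vertex $g$. A current $\bn$ assigns nonnegative integers to the bonds, including the ghost bonds, and has weight
\[
w^h(\bn)=\prod_e\frac{(\beta J_e)^{n_e}}{n_e!}\prod_x\frac{h_x^{n_{xg}}}{n_{xg}!}.
\]
Let $\partial\bn$ be the set of vertices other than $g$ at which $\bn$ has odd degree, and let $Z^h=\sum_{\partial\bn=\vno}w^h(\bn)$. Then $\Exp{\sigma_B}^h=\sum_{\partial\bn=B}w^h(\bn)/Z^h$. We use the measures
\[
\W^{B,B'}[\,\cdot\,]=\sum_{\partial\bn=B,\ \partial\bn'=B'}\frac{w^h(\bn)}{Z^h}\,\frac{w^0(\bn')}{Z^0}\,(\,\cdot\,),\qquad\W^B=\W^{B,\vno}.
\]
In source sets, $u$ stands for $\{u\}$ and $uv$ for $\{u\}\triangle\{v\}$. We write $u\lra v$ if $u$ and $v$ are joined by a path that avoids $g$ and on which $\bn+\bn'>0$. Let $\cC(u)=\{v:u\lra v\}$.

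We recall the source-switching lemma \cite{ghs,a82}, in the form where the second current lives on a subgraph \cite[Lemma~2.3]{s07}. If the sum of the two currents connects $u$ to $v$ within that subgraph, then the sources $u,v$ may be toggled in both currents, keeping their sum and the total weight. The operation changes the currents only along a connecting path. In particular, for any function $F$ of $\bn+\bn'$,
\begin{equation}\label{switch}
\W^{B,B'}[F\ind_{u\lra v}]=\W^{B\triangle uv,\,B'\triangle uv}[F\ind_{u\lra v}],
\end{equation}
and therefore
\begin{equation}\label{conn}
\W^B[u\lra v]=\Exp{\sigma_u\sigma_v}^0\Exp{\sigma_B\sigma_u\sigma_v}^h.
\end{equation}
The right-hand side of \eqref{conn} also bounds the weight of the event that $\bn$ alone connects $u$ to $v$ without using $g$.

By the GHS inequality \cite{ghs}, $\partial m(x)/\partial h_y=\Exp{\sigma_x;\sigma_y}^h\ge0$ is nonincreasing in $h$. Hence
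\begin{gather}
m^{h+h'}\le m^h+m^{h'},\qquad|m^h(x)-m^{h'}(x)|\le\sum_y\Exp{\sigma_x\sigma_y}^0|h_y-h'_y|,\label{ghs}\\
0\le E(u,v):=\Exp{\sigma_u\sigma_v}^h-\Exp{\sigma_u\sigma_v}^0\le m(u)m(v).\label{E}
\end{gather}
We also need three standard estimates.

\begin{lmm}
For any ferromagnet with $h\ge0$, any finite vertex sets $A,B$ and any vertex $u$,
\begin{align}
0&\le\Exp{\sigma_B}^h-\Exp{\sigma_B}^0\le\sum_{b\in B}m(b),\label{ia}\\
0&\le\Exp{\sigma_B}^h-\Exp{\sigma_B}^h_A\le\sum_{b\in B}\sum_{w\in A}\Exp{\sigma_b\sigma_w}^0\Exp{\sigma_B\sigma_b\sigma_w}^h,\label{ib}\\
0&\le\Exp{\sigma_B;\sigma_u}^h\le\sum_{b\in B}\Exp{\sigma_b\sigma_u}^0\Exp{\sigma_B\sigma_b}^h.\label{ic}
\end{align}
\end{lmm}

\begin{proof}
The lower bounds are Griffiths' inequalities. For \eqref{ia}, condition on the Fortuin--Kasteleyn cluster of $g$. It meets $B$ with probability at most $\sum_bm(b)$. Otherwise, the conditional expectation of $\sigma_B$ is a zero-field expectation on a subgraph.

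For \eqref{ib}, let $\partial\bn=B$, and let $Y$ be the set of vertices connected to $B$ by $\bn$ without using $g$. The event $Y\cap A\ne\vno$ is bounded using \eqref{conn}. A given $Y$ disjoint from $A$ has weight $Z^h_Y/Z^h$ times a factor that is unaffected by deleting $A$. By Griffiths' inequality, $Z^h_Y/Z^h\le Z^h_{Y\cup A}/Z^h_A$. So these sets contribute at most $\Exp{\sigma_B}^h_A$.

For \eqref{ic}, we may assume $u\notin B$. Let $\partial\bn=B\cup\{u\}$. If the cluster of $u$, taken without $g$, misses $B$, then conditioning on it gives a contribution of at most $m(u)\Exp{\sigma_B}^h$. Otherwise, use \eqref{conn}.
\end{proof}

All arguments with currents below are carried out in finite volume. The resulting statements about spin correlations pass to the infinite-volume limit.

\subsection{A correlation identity}\label{ss:id}
To make the paths of the high-temperature expansion self-avoiding, we split the vertices as in \cite{f}. Replace each site $x$ by a chain of \emph{nodes} joined by infinite couplings. The chain has one interior node for each bond at $x$, and that bond is attached to it, in a translation-invariant order. One end node is again called $x$. The other is called $x^\dagger$ and carries the field $h_x$. Every node has degree one or three. Put $t_{uv}=1$ on chain edges and $t_{uv}=\tanh(\beta J_e)$ on a bond $e$, so that an edge has Boltzmann weight $1+t_{uv}\sigma_u\sigma_v$.

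This does not change the model, and we evaluate functions on $\Zd$ at a node by using its site. After deleting a finite set $K$ of nodes and contracting the remaining chain edges, we have an ordinary ferromagnet with $\Exp{\sigma_u\sigma_v}^0_K\le G_\beta(u,v)$ and $m_K\le m$. Inequalities \eqref{E}--\eqref{ic} hold for nodes in this model, as one sees by letting finite chain couplings tend to infinity.

A \emph{path} $\gamma=(\gamma_0,\dots,\gamma_n)$ is always a self-avoiding path of nodes. Write $\gamma_\e=\gamma_n$ and $\gamma^-=\{\gamma_0,\dots,\gamma_{n-1}\}$. In finite volume, let $\cZ_K$ be the sum of $\prod t_{uv}$ over the even subgraphs that avoid $K$. For $\gamma$ disjoint from $K$, define
\[
\mu_K(\gamma)=\frac{\cZ_{K\cup\gamma^-}}{\cZ_K}\prod_{i<n}t_{\gamma_i\gamma_{i+1}},\qquad\mu=\mu_\vno.
\]
For $z\in K$, we have
\begin{equation}\label{zeta}
\frac{\cZ_{K\setminus\{z\}}}{\cZ_K}=1+\sum_{\{u,v\}}t_{zu}t_{zv}\Exp{\sigma_u\sigma_v}^0_K,
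\end{equation}
where the sum is over pairs of distinct neighbors of $z$. So $\mu_K(\gamma)$ has an infinite-volume limit, which is left-continuous in $\beta$. It satisfies
\begin{equation}\label{path}
\mu_K(\gamma\circ\gamma')=\mu_K(\gamma)\,\mu_{K\cup\gamma^-}(\gamma'),\qquad
\sum_{\gamma:u\to v}\mu_K(\gamma)\le\Exp{\sigma_u\sigma_v}^0_K,
\end{equation}
with equality in the second relation if $u$ has at most two neighbors outside $K$. Indeed, for $u\ne v$ the sum enumerates those graphs in the high-temperature expansion in which $u$ has degree one. It follows that the paths from $u$ to $v$ that visit $w_1,\dots,w_j$ in this order have total weight at most
\begin{equation}\label{visit}
G_\beta(u,w_1)\,G_\beta(w_1,w_2)\cdots G_\beta(w_j,v).
\end{equation}
Since $G\in\ell^2$, the paths that leave a large ball have uniformly small total weight. The equality case of \eqref{path} therefore persists in infinite volume.

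For any path $\gamma$ and node $y$, deleting $\gamma_0,\gamma_1,\dots$ one at a time and applying \eqref{ib} gives
\begin{equation}\label{last}
G_\beta(\gamma_\e,y)\le2\sum_{\xi}G(\xi_\e,\gamma_\e)\,\Exp{\sigma_{\xi_\e}\sigma_y}^0_{\xi^-},
\end{equation}
where $\xi$ runs over the initial segments of $\gamma$, including $\gamma$ itself. This is a form of the last-intersection decomposition familiar from bubble bounds for self-avoiding walk \cite{ms}.

Let $\gamma$ be a path from a node $z$ to an end node $x$. If $z$ has degree one, put $\cV(\gamma)=0$. Otherwise, let $z_1,z_2$ be the neighbors of $z$ other than $\gamma_1$, and put
\[
\cV(\gamma)=t_{zz_1}t_{zz_2}\,E_\gamma(z_1,z_2)\,m_{\gamma\setminus\{z\}}(z).
\]
By \eqref{E},
\begin{equation}\label{Vbd}
0\le\cV(\gamma)\le m(z)\,m(z_1)\,m(z_2).
\end{equation}

\begin{prp}\label{prp:id}
Let $h\ge0$ be finite. If $h$ has finite support or $\beta<\bc$, then
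\begin{equation}\label{id}
m(x)=\sum_{y\in\Zd}G_\beta(x,y)\tanh h_y-\sum_z\sum_{\gamma:z\to x}\mu(\gamma)\,\cV(\gamma).
\end{equation}
\end{prp}

\begin{proof}
Let $S_n=\sum\mu(\gamma)m_{\gamma^-}(\gamma_\e)$, summed over the $n$-step paths from $x$. Then $S_0=m(x)$. Also $S_n\to0$, because $\sum_nS_n\le C\sum_yG_\beta(x,y)m(y)<\infty$ by \eqref{path} and \eqref{ghs}.

Consider a term of $S_n$, and let $z=\gamma_\e$. If $z=y^\dagger$, then $z$ is isolated once $\gamma^-$ is deleted, so $m_{\gamma^-}(z)=\tanh h_y$. Otherwise $z$ carries no field and has at most two remaining neighbors $z_1,z_2$. Write $t_i=t_{zz_i}$, with $t_i=0$ for a missing neighbor. Summing over $\sigma_z$ gives
\begin{equation}\label{cavity}
m_{\gamma^-}(z)\Big(1+t_1t_2\Exp{\sigma_{z_1}\sigma_{z_2}}^h_\gamma\Big)=t_1m_\gamma(z_1)+t_2m_\gamma(z_2).
\end{equation}
Let $\zeta=1+t_1t_2\Exp{\sigma_{z_1}\sigma_{z_2}}^0_\gamma$, and let $\tilde\gamma$ be the reversal of $\gamma$. By \eqref{zeta}, the extension $\gamma z_i$ of $\gamma$ by one step has weight $t_i\mu(\gamma)/\zeta$. Since $x$ has degree one, we also have $\mu(\tilde\gamma)=\mu(\gamma)/\zeta$. Multiplying \eqref{cavity} by $\mu(\gamma)/\zeta$, we obtain
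\[
\mu(\gamma)m_{\gamma^-}(z)=\sum_i\mu(\gamma z_i)m_\gamma(z_i)-\mu(\tilde\gamma)\cV(\tilde\gamma).
\]
The first terms on the right add up to $S_{n+1}$. Now sum $S_n-S_{n+1}$ over $n$, and use $\sum_{\gamma:x\to y^\dagger}\mu(\gamma)=G_\beta(x,y)$.
\end{proof}

\subsection{Local limits}\label{ss:local}
Let $\beta_n\le\bc$ tend to $\bc$. A sequence of finite fields $h_n\ge0$, with normalizations $M_n\to0$, is \emph{flat at level $\ell$} if
\[
\|m^{h_n}\|_\infty\le M_n,\qquad\frac{m^{h_n}(x)}{M_n}\to\ell,\qquad\frac{h_n(x)}{M_n}\to0\qquad\text{for every }x.
\]
Similarly, a sequence of test functions $\phi_n\ge0$, with normalizations $N_n$, is \emph{flat at level $\ell'$} if
\[
\|G_{\beta_n}*\phi_n\|_\infty\le N_n,\qquad\frac{G_{\beta_n}*\phi_n(x)}{N_n}\to\ell',\qquad\frac{\phi_n(x)}{N_n}\to0\qquad\text{for every }x.
\]
We drop the index $n$. Examples with positive levels are given in Section~\ref{ss:const}.

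The proof of the next lemma adapts the mixing argument of Aizenman and Duminil-Copin \cite{ad} to a model with a field. Panis \cite{p} used that argument to construct the incipient infinite cluster.

\begin{lmm}\label{lmm:one}
For finite node sets $K$ and $B$ with $|B|$ odd, there is a number $\nu_K(B)$ such that $\Exp{\sigma_B}^h_K/M\to\ell\,\nu_K(B)$ along every sequence of fields that is flat at level $\ell$.
\end{lmm}

\begin{proof}
By \eqref{ia}, the ratio is bounded, and it tends to zero if $\ell=0$. Assume $\ell>0$. There are four steps.

\step{Step 1: A second-moment bound.}
We claim that
\begin{equation}\label{2nd}
\W^o[u,v\in\cC(o)]\le G(o,u)G(u,v)m(v)+G(o,v)\Exp{\sigma_u\sigma_v}^hm(u).
\end{equation}
Let $Y=m_{\cC(v)}(u)$ and $Y'=\Exp{\sigma_o\sigma_u}^0_{\cC(v)}$. They are bounded by $y=m(u)$ and $y'=\Exp{\sigma_o\sigma_u}^0$, respectively. By switching and then conditioning on $\cC(v)$, the left-hand side of \eqref{2nd} equals
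\[
\W^{u,ou}[u\lra v]=\W^\vno[yy'-YY']\le y'\,\W^\vno[y-Y]+y\,\W^\vno[y'-Y'].
\]
The last two expectations are $\W^u[u\lra v]$ and $\W^{\vno,ou}[u\lra v]$. Applying \eqref{switch} to each proves \eqref{2nd}.

\step{Step 2: Averaging over scales.}
For every $\vep>0$, there is a finitely supported $\alpha\ge0$ on $\Zd$ with
\begin{equation}\label{alpha}
\sum_u\alpha_uG(u)=1,\qquad2\sum_{u,v}\alpha_u\alpha_vG(u)G(u,v)\le1+\vep,\qquad\sum_u\alpha_uG(u)^2\le\vep.
\end{equation}
To see this, let $\Sigma(R)=\sum_{x\in V_R}G(x)$, $\alpha^j=\ind_{V_{R_j}}/\Sigma(R_j)$ and $\alpha=k^{-1}\sum_{j\le k}\alpha^j$. Consider $I_{ij}=\sum_{u,v}\alpha^i_u\alpha^j_vG(u)G(u,v)$. For $i\le j$, we have $I_{ij}\le\Sigma(R_i+R_j)/\Sigma(R_j)$. This bound is at most $C$ if $i=j$, and it tends to $1$ as $R_j\to\infty$ if $i<j$. For $i>j$, we have $I_{ij}\le|V_{R_j}|\,\|G\|_2^2/\Sigma(R_i)$. The last sum in \eqref{alpha} is at most $\|G\|_2^2/\Sigma(R_1)$. It suffices to take $k$ large and then $1\ll R_1\ll\dots\ll R_k$.

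Let $X=\sum_u\alpha_u\ind_{o\lra u}$. By \eqref{conn}, $\W^o[X]/m(o)\to1$. By \eqref{2nd} and \eqref{ia}, $\limsup\W^o[X^2]/m(o)\le1+\vep$. Since $\W^o$ has total mass $m(o)$, the Schwarz inequality gives
\begin{equation}\label{conc}
\limsup\frac{\W^o[\,|1-X|\,]}{m(o)}\le\sqrt\vep.
\end{equation}

\step{Step 3: Odd local functions.}
For a finite set $H$ of bonds, let $F=\prod_{\{x,y\}\in H}e^{-\beta J_{x,y}\sigma_x\sigma_y}$, and let $I$ be the indicator that $\bn+\bn'$ vanishes on $H$. By \eqref{switch},
\[
\W^o[I]=\Exp{\sigma_oF}^h\Exp{F}^0,\qquad\W^o[IX]=\sum_u\alpha_u\Exp{\sigma_uF}^h\Exp{\sigma_o\sigma_uF}^0.
\]
Here $0\le\Exp{\sigma_o\sigma_uF}^0\le G(u)$, because it is a restricted sum over currents. By \eqref{ic} and \eqref{ia}, we have $\Exp{\sigma_uF}^h=m(u)\Exp{F}^h+O_H(G(u)M)$ and $\Exp{F}^h-\Exp{F}^0\to0$. Hence \eqref{alpha} and \eqref{conc} imply
\[
\limsup\bigg|\frac{\Exp{\sigma_oF}^h}{m(o)}-\sum_u\alpha_u\Exp{\sigma_o\sigma_uF}^0\Big|_{\beta=\bc}\bigg|\le C_{H,\ell}\sqrt\vep.
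\]
The sum does not depend on the sequence, and $\vep$ is arbitrary. So $\Exp{\sigma_oF}^h/m(o)$ converges to a limit that is the same for all flat sequences. By \eqref{ia}, this remains true if $\beta$ is replaced by $\bc$ in the definition of $F$. As $H$ varies, the functions $\sigma_oF$ span the odd local functions. This proves the lemma for $K=\vno$.

\step{Step 4: Deleted nodes.}
Choose a ball $\Lambda$ containing the sites of $K\cup B$. Given the spins outside $\Lambda$, let $\Xi$ and $\Xi_K$ be the partition functions in $\Lambda$ before and after deleting $K$. Let $\Xi_{K,B}$ be $\Xi_K$ with $\sigma_B$ inserted. Then
\[
\Exp{\sigma_B}^h_K=\frac{\Exp{\Xi_{K,B}/\Xi}^h}{\Exp{\Xi_K/\Xi}^h}.
\]
Both ratios are local functions that depend smoothly on $\beta$ and $h|_\Lambda$. Setting $h|_\Lambda=0$ in them changes them by $o(M)$. It makes the first one odd, and the second one even and positive. Step~3 and \eqref{ia} now complete the proof.
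\end{proof}

There is a linear version of the lemma. If the test functions $\phi$ are flat at level $\ell'$, then
\begin{equation}\label{lin}
\frac1N\sum_{x\in\Zd}\phi(x)\Exp{\sigma_u\sigma_x}^0_K\to\ell'\,\nu_K(\{u\}).
\end{equation}
Indeed, by monotone convergence we may assume that each $\phi_n$ has finite support. Apply the lemma to $h_n=s_n\phi_n$ and $M_n=s_nN_n$, with $s_n\downarrow0$ sufficiently fast. This gives \eqref{lin} with $\sigma_{x^\dagger}$ in place of $\sigma_x$. The two versions differ only at the finitely many sites that meet $K$, where $\phi(x)=o(N)$.

To localize clusters and paths, we use the quantity
\[
\vep_k=\sum_wG(w)\min\bigg\{G(w),\sum_{y\notin V_k}G(y)G(y,w)\bigg\}.
\]
Since $G\in\ell^2$, dominated convergence gives $\vep_k\to0$. A localization similar to the next lemma appears in \cite{p}.

\begin{lmm}\label{lmm:two}
Fix nodes $u$ and $v$.
\begin{enumerate}
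\item[(a)] For every finite $K$, there is a number $\nu'_K(u,v)$ such that $E_K(u,v)/M^2\to\ell^2\nu'_K(u,v)$ along every sequence of fields that is flat at level $\ell$.
\item[(b)] For every $\vep>0$, there is $\delta>0$ such that, for all $\beta\le\bc$, all finite $h\ge0$ and all finite node sets $K,A$ with $\sum_{w\in A}G(w)\le\delta$,
\[
|E_K(u,v)-E_{K\cup A}(u,v)|\le\vep\|m\|_\infty^2.
\]
\end{enumerate}
\end{lmm}

\begin{proof}
We may assume $u,v\notin K$. Use currents on the graph obtained by deleting $K$ and contracting the chain edges, and let $M\ge\|m\|_\infty$. By \eqref{conn} and conditioning on $\cC=\cC(u)$,
\[
E_K(u,v)=\W^{uv}[u\not\lra v]=\W^u[m_{K\cup\cC}(v)].
\]
Let $\cC_k$ be the cluster of $u$ formed by the bonds inside $V_k$, and let $E^k_K=\W^u[m_{K\cup\cC_k}(v)]$. By \eqref{ib},
\[
0\le E^k_K-E_K(u,v)\le CM\sum_wG(w)\,\W^u[w\in\cC\setminus\cC_k].
\]
By \eqref{conn}, $\W^u[w\in\cC]\le G(u,w)M$. Moreover, $\W^u[w\in\cC\setminus\cC_k]=\W^{w,uw}[w\notin\cC_k]$. On the latter event, $\bn'$ connects $u$ to a vertex outside $V_k$. By \eqref{conn} at zero field, its weight is at most $CM\sum_{y\notin V_k}G(y)G(y,w)$. Therefore
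\begin{equation}\label{trunc}
0\le E^k_K-E_K(u,v)\le C\vep_kM^2.
\end{equation}

By inclusion--exclusion, the indicator of $\{\cC_k=Y\}$ is a linear combination of the indicators $I$ from Step~3 above. So $E^k_K$ is a linear combination of at most $C_k$ products
\[
\Exp{\sigma_B}^h_K\,\Exp{\sigma_{B'}}^0_K\,m_{K\cup Y}(v),
\]
where $|B|$ is odd, $|B'|$ is even, and $B,B',Y$ lie over $V_k$. The coefficients are bounded by $C_k$. They depend only on $\beta$, continuously, and on the part of $K$ over $V_k$.

By Lemma~\ref{lmm:one}, $E^k_K/M^2\to\ell^2c_k$, where $c_k$ does not depend on the flat sequence. By \eqref{trunc}, $(c_k)$ is a Cauchy sequence, and (a) follows.

For (b), fix $k$ so that the error in \eqref{trunc} is at most $\vep M^2/3$. If $\delta$ is small, then $A$ has no node over $V_k$. By \eqref{ib} and \eqref{ia}, deleting $A$ changes each product by at most $C_k\delta M^2$. Decreasing $\delta$ proves (b).
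\end{proof}

For a test function $\phi\ge0$ and a site $y$, define
\begin{align*}
T(y)&=\sum_{z\text{ node of }y}\ \sum_x\phi(x)\sum_{\gamma:z\to x}\mu(\gamma)\cV(\gamma),\\
\mathcal E(y)&=\frac12\sum_vJ_{y,v}\sum_{x,x'}\phi(x)\phi(x')\Exp{\sigma_x\sigma_{x'};\sigma_y\sigma_v}^0.
\end{align*}

\begin{prp}\label{prp:local}
There are constants $\lambda,\kappa\in[0,\infty)$ such that, for fields flat at level $\ell$ and test functions flat at level $\ell'$,
\[
\frac{T(o)}{NM^3}\to\lambda\,\ell'\ell^3,\qquad\frac{\mathcal E(o)}{N^2}\to\kappa\,\ell'^2.
\]
\end{prp}

We will see in Lemma~\ref{lmm:const} that this $\lambda$ is the one in \eqref{lambda}.

\begin{proof}
For finitely supported $\phi$, $\mathcal E(o)$ is the limit as $s\downarrow0$ of $s^{-2}\sum_vJ_{o,v}E(o,v)$ in the field $s\phi$. So the second limit follows from Lemma~\ref{lmm:two}(a), in the same way as \eqref{lin}.

For the first limit, give a path from a node $z$ of $o$ to $x$ the mass $\phi(x)\mu(\gamma)/N$. The total mass is bounded, and the paths with $x\in V_k$ have mass $o(1)$. For any other path, let $\xi$ be its initial segment up to the first node outside $V_k$. By \eqref{visit}, the integral of $\sum_{w\in\gamma\setminus\xi}G(w)$ is at most $C\vep_k$. So this sum exceeds $\delta$ only on a set of mass at most $C\vep_k/\delta$.

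Given $\vep>0$, Lemma~\ref{lmm:two}(b) and \eqref{ib} let us choose $\delta$ so that $|\cV(\gamma)-\cV(\xi)|\le\vep M^3$ off this set. Here $\cV(\xi)$ is defined by the same formula as $\cV(\gamma)$, and both lie in $[0,M^3]$. Summing over the continuations of $\xi$ with \eqref{path}, we obtain
\[
\bigg|\frac{T(o)}{NM^3}-\sum_\xi\mu(\xi)\,\frac{\cV(\xi)}{M^3}\,\frac1N\sum_x\phi(x)\Exp{\sigma_{\xi_\e}\sigma_x}^0_{\xi^-}\bigg|\le C\Big(\vep+\frac{\vep_k}\delta\Big)+o(1).
\]
There are finitely many $\xi$. By Lemmas~\ref{lmm:one} and~\ref{lmm:two}(a) and by \eqref{lin}, the sum over $\xi$ converges to $\lambda_k\ell'\ell^3$, where $\lambda_k\ge0$ does not depend on the sequences. The bound shows that $(\lambda_k)$ is a Cauchy sequence, and its limit $\lambda$ has the required property.
\end{proof}

\subsection{Slowly varying fields}\label{ss:const}
Let $f,f'\ge0$ be compactly supported Lipschitz functions on $\Rd$, and write $f_L=f(\cdot/L)$. By \eqref{H},
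\begin{equation}\label{dom}
G*f_L(y)\le CL^2(1+|y|/L)^{2-d}.
\end{equation}
Take $h=sf_L$ with $0<s\le L^{-3}$. By \eqref{ghs} and translation invariance, $m\le s\,G*f_L$ and, for $|y-y'|=1$,
\begin{equation}\label{lip}
|m(y)-m(y')|\le CsL,\qquad|G_\beta*f'_L(y)-G_\beta*f'_L(y')|\le CL.
\end{equation}
Let $L\to\infty$ and $\beta\to\bc$, and recenter at an arbitrary sequence of sites. Along a subsequence, $h$ and $\phi=f'_L$ are then flat, with $M=CsL^2$ and $N=CL^2$. So Proposition~\ref{prp:local} gives, uniformly in $y$ and $s$,
\[
T(y)=\lambda\,(G_\beta*f'_L)(y)\,m(y)^3+o(s^3L^8),\qquad\mathcal E(y)=\kappa\,(G_\beta*f'_L)(y)^2+o(L^4).
\]
By \eqref{Vbd}, \eqref{E} and \eqref{dom}, both relations can be summed over $y$, since $(1+|x|)^{4-2d}$ is integrable. Write $(\cdot,\cdot)$ for the inner product. Proposition~\ref{prp:id} at $\beta=\bc$ yields
\begin{equation}\label{weak}
(f'_L,m)=\big(G*f'_L,\ \tanh(sf_L)-\lambda m^3\big)+o(s^3L^{d+8}),
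\end{equation}
uniformly in $0<s\le L^{-3}$. Also $\partial_\beta(\phi,G_\beta*\phi)=\sum_y\mathcal E(y)$. This is exact in finite volume, and its integrated form passes to infinite volume by dominated convergence. Hence
\begin{equation}\label{deriv}
\partial_\beta(f_L,G_\beta*f_L)=\kappa\,\|G_\beta*f_L\|_2^2+o(L^{d+4})\qquad(L\to\infty,\ \beta\uparrow\bc).
\end{equation}

\begin{lmm}\label{lmm:const}
The constants $\kappa$ and $\lambda$ are positive, and \eqref{lambda} holds. Moreover,
\begin{equation}\label{chi}
\chi(\beta)\sim\frac1{\kappa(\bc-\beta)}\quad\text{as }\beta\uparrow\bc,
\end{equation}
and, for every $\beta\le\bc$ and every field $h\ge0$,
\begin{equation}\label{third}
m^h\le C\|h\|_\infty^{1/3}.
\end{equation}
\end{lmm}

For the nearest-neighbor model, \eqref{chi} is due to Panis \cite{p} and \eqref{third} to Aizenman and Fern\'andez \cite{af}.

\begin{proof}
\emph{Step 1: The susceptibility.}
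As $\beta\uparrow\bc$, the test function $\phi\equiv1$ is flat at level $1$, with $N=\chi(\beta)$. By translation invariance, $\chi'=\mathcal E(o)=(\kappa+o(1))\chi^2$. So $1/\chi=(\kappa+o(1))(\bc-\beta)$. The bubble condition $G\in\ell^2$ implies $\chi(\beta)\le C/(\bc-\beta)$ \cite{a82,ag}, and hence $\kappa>0$.

\step{Step 2: Positivity of $\lambda$.}
Let $\beta=\bc$, $f'=f\not\equiv0$ and $F=G*f_L$, so that $\|F\|_4^4\asymp L^{d+8}$. Let $\mathcal K_L$ be the fourth cumulant of $\sum_xf_L(x)\sigma_x$ at zero field. Comparing the terms of order $s^3$ in \eqref{weak} as $s\downarrow0$, we find
\begin{equation}\label{u4}
\lambda=\lim_{L\to\infty}\frac{-\mathcal K_L}{6\|F\|_4^4}.
\end{equation}

By Aizenman's identity \cite{a82}, the fourth cumulant of $\sigma_x,\sigma_y,\sigma_{x'},\sigma_{y'}$ at zero field equals $-2\W^{xy,x'y'}[x\lra x']$. The odd bonds of a current with sources $xy$ extend uniquely, by chain edges, to a graph of the high-temperature expansion. This graph contains a given path $\gamma:x\to y$ with weight $\mu(\gamma)$. Let $\Q$ give each path $\gamma:x\to y$, for $x,y\in\Zd$, the mass $f_L(x)f_L(y)\mu(\gamma)$. Let $I$ be the number of nodes common to two paths. Then, using Fatou's lemma for the infinite-volume limit,
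\[
-\mathcal K_L\ge2\,\Q^{\otimes2}[I>0].
\]

Put $p(w)=\Q[w\in\gamma]$. Multiply \eqref{last} by $f_L(x)f_L(y)\mu(\gamma)$, and sum over $x,y$ and $\gamma:x\to z$. By \eqref{path}, this gives $F(z)^2\le2\sum_wG(w,z)^2p(w)$. By Young's inequality, $\Q^{\otimes2}[I]=\sum_wp(w)^2\ge c\|F\|_4^4$. On the other hand, by \eqref{visit},
\[
\Q^{\otimes2}[I^2]\le\sum_{w,w'}\big(2F(w)G(w,w')F(w')\big)^2\le C\|F\|_4^4.
\]
The Schwarz inequality gives $\Q^{\otimes2}[I>0]\ge c\|F\|_4^4$. Hence $\lambda>0$.

\step{Step 3: Constant fields.}
Let $\beta<\bc$, and let $h>0$ be constant. If $\beta\uparrow\bc$ and $m\to0$, then $h\to0$, because $m\ge\tanh h$. Also $h/m\to0$, because $m\ge h\sum_{x\in V_k}G_\beta(x)-C_kh^3$ for every $k$. So the fields are flat at level $1$, with $M=m$. By translation invariance, \eqref{id} reads $m=\chi\tanh h-T(o)$ with $\phi\equiv1$. Therefore
\begin{equation}\label{eos}
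\tanh h=\frac m{\chi(\beta)}+(\lambda+o(1))\,m^3\qquad(\beta\uparrow\bc,\ m\to0).
\end{equation}

In particular, there is $m_0>0$ such that, for $\beta$ near $\bc$, $m\le m_0$ implies $\lambda m^3\le2h$. By \eqref{ghs}, $m$ is continuous in $h$ and vanishes at $h=0$. It follows that $m\le(2h/\lambda)^{1/3}$ whenever $2h<\lambda m_0^3$. Letting $\beta\uparrow\bc$ and using monotonicity proves \eqref{third}. Finally, \eqref{lambda} follows from \eqref{eos} by taking $\beta=\beta(h)$ sufficiently close to $\bc$.
\end{proof}

\subsection{The 2-spin expectation on large scales}\label{ss:screen}
Let $\Phi$ be the fundamental solution of $-\Delta$ on $\Rd$. Note that $\int_{|x|\le1}\Phi=1/(2(d-2))$.

\begin{prp}\label{prp:screen}
\leavevmode
\begin{enumerate}
\item[(a)] For all $\beta<\bc$ close enough to $\bc$, there are an integer $R\le C(\bc-\beta)^{-1/2}$ and a function $P\ge0$ on $Q_R$ with $\sum_zP(z)\le\frac12$ such that the following holds. Consider any model on $\Zd$ whose couplings are at least $\beta J$, with equality on the bonds inside $x+Q_R$, and vanish where $J$ does. Suppose that its field is nonnegative and vanishes on $x+Q_R$. Then its magnetization satisfies
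\begin{equation}\label{SL}
m(x)\le\sum_{z\in Q_R}P(z)\,m(x+z).
\end{equation}
\item[(b)] Along any sequence $L\to\infty$ with $a_L/L^2\to a$, the measures $L^{-2}\sum_xG(x)\delta_{x/L}$ converge vaguely to $a\,\Phi(x)\,dx$.
\end{enumerate}
\end{prp}

\begin{proof}
There are four steps.

\step{Step 1: Tightness.}
Given any sequence $L\to\infty$, consider the measures $L^{-2}\sum_xG_{\bc-\tau/L^2}(x)\delta_{x/L}$. They are monotone in $\tau$. By Helly's theorem, they converge vaguely along a subsequence, for all $\tau\ge0$ simultaneously. By \eqref{H} and \eqref{chi}, the limits have densities $g_\tau$ with
\[
g_\tau\le g_0\asymp|x|^{2-d},\qquad\int g_\tau\le\frac1{\kappa\tau}.
\]
Integrating \eqref{deriv} gives
\[
\big(f,(g_\tau-g_{\tau'})*f\big)=\kappa\int_\tau^{\tau'}\|g_s*f\|_2^2\,ds\qquad(0\le\tau<\tau').
\]
In particular, $g_\tau\uparrow g_0$ as $\tau\downarrow0$. By polarization, the identity extends to signed $f$, and so the Fourier transforms satisfy
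\begin{equation}\label{ode}
\partial_\tau\hat g_\tau(p)=-\kappa\,\hat g_\tau(p)^2\qquad(\tau>0).
\end{equation}

Since $\int g_0=\infty$, this forces $\hat g_\tau(0)=1/(\kappa\tau)$. By \eqref{chi}, that is also the limit of the total masses, so no mass escapes to infinity. As the original sequence was arbitrary, we conclude that
\begin{equation}\label{tight}
\lim_{b\to\infty}\ \limsup_{\beta\uparrow\bc}\ \frac1{\chi(\beta)}\sum_{|y|>b\sqrt{\chi(\beta)}}G_\beta(y)=0.
\end{equation}

\step{Step 2: Stopping the path.}
In the Simon--Lieb inequality \cite{si,li}, a path is stopped on the boundary of a box. We stop it at random instead, at a rate that grows near the boundary. Let
\[
q(z)=\max\{1,\,R-r_0-\|z\|_\infty\}^{-2},\qquad\pi(\gamma)=q(\gamma_\e)\prod_{w\in\gamma^-}(1-q(w)).
\]
A path from $o$ with $\pi(\gamma)>0$ stays over $Q_R$. Let $P(z)$ be the sum of $\mu(\gamma)\pi(\gamma)$ over the paths from $o$ to the nodes of $z$, where $\mu$ is taken at $\beta$.

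Consider a model as in (a), with $x=o$. By Griffiths' inequality, the bracket in \eqref{cavity} for this model is at least the number $\zeta$ for the homogeneous zero-field model. Hence
\[
\mu(\gamma)m_{\gamma^-}(\gamma_\e)\le\sum_i\mu(\gamma z_i)m_\gamma(z_i)\qquad\text{whenever }q(\gamma_\e)<1.
\]
Starting from $m(o)$, keep the fraction $q(\gamma_\e)$ of each term and apply this inequality to the rest. The procedure terminates, and $m_{\gamma^-}\le m$ gives \eqref{SL}.

\step{Step 3: The total mass of $P$.}
The reason for our choice of $q$ is that
\begin{equation}\label{q}
\sum_{z\in Q_R}G(w,z)^2q(z)\le Cq(w)\qquad(w\in Q_R).
\end{equation}
Indeed, on $Q_R$ the function $q$ is comparable to the sum of $(1+\mathrm{dist}(\cdot,H))^{-2}$ over the faces $H$ of $Q_R$. The sum of $G(w,\cdot)^2$ over a coordinate hyperplane at distance $k$ from $w$ is at most $C(1+k)^{3-d}\le C(1+k)^{-2}$, because $d\ge5$. So \eqref{q} follows from $\sum_{k\in\mathbb Z}(1+|k|)^{-2}(1+|j-k|)^{-2}\le C(1+|j|)^{-2}$.

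Write $|P|=\sum_zP(z)<\infty$ and $\chi=\chi(\beta)$. Multiply \eqref{last} by $\mu(\gamma)\pi(\gamma)$, and sum over $y\in\Zd$ and over the paths $\gamma$ from $o$. For an initial segment $\xi$, bound $\pi(\gamma)$ by $q(\gamma_\e)\prod_{w\in\xi^-}(1-q(w))$. Then sum over the rest of $\gamma$ using \eqref{path} and \eqref{q}. The result is
\begin{equation}\label{Pbd}
\chi|P|\le C\sum_{y\in\Zd}\ \sum_{\xi:\,\xi_0=o}\mu(\xi)\pi(\xi)\Exp{\sigma_{\xi_\e}\sigma_y}^0_{\xi^-}.
\end{equation}

Let $\vartheta=\chi^{-1}\sum_{y\notin Q_{R/4}}G_\beta(y)$. We cover the double sum by three cases.
\begin{enumerate}
\item[(i)] $y\notin Q_{R/4}$. By the equality in \eqref{path}, the sum over $\xi$ equals $\sum_{\omega:o\to y}\mu(\omega)\sum_\xi\pi(\xi)$, where now $\xi$ runs over the initial segments of $\omega$. The inner sum is at most $1$. So this case contributes at most $\vartheta\chi$.
\item[(ii)] $y\in Q_{R/4}$ and $\xi_\e\notin Q_{R/2}$. Summing over $y$ first gives at most $\vartheta\chi|P|$.
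\item[(iii)] $\xi_\e\in Q_{R/2}$. Here $\pi(\xi)\le CR^{-2}$, so this case contributes at most $C\chi^2/R^2$.
\end{enumerate}
Thus $|P|\le C(\vartheta+\vartheta|P|+\chi/R^2)$. Take $R=\lceil b\sqrt\chi\,\rceil$ with $b$ a large constant. Then \eqref{tight} gives $|P|\le\frac12$ for $\beta$ near $\bc$. Together with \eqref{chi}, this proves (a).

\step{Step 4: Identification of the limit.}
Apply \eqref{SL} with an infinite field at a single site $y\notin Q_R$. This gives $G_\beta(y)\le\sum_zP(z)G_\beta(y-z)$, and so $\sum_{y\notin Q_{jR}}G_\beta(y)\le2^{-j}\chi$. Hence $\int|x|^kg_\tau\le C\tau^{-1-k/2}$ for $k=2,4$. By $\Zd$-symmetry,
\[
\kappa\tau\,\hat g_\tau(p)=1-b_\tau|p|^2/\tau+O(|p|^4/\tau^2),\qquad0\le b_\tau\le C.
\]
For fixed $p$ and large $\tau$, it follows that $1/\hat g_\tau(p)-\kappa\tau=\kappa b_\tau|p|^2+O(|p|^4/\tau)$. By \eqref{ode}, the left-hand side does not depend on $\tau>0$. Letting $\tau\to\infty$, we obtain
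\[
\hat g_\tau(p)=\frac1{b'|p|^2+\kappa\tau}
\]
for some $b'\ge0$. Since $g_\tau$ is an integrable function, $b'>0$. Letting $\tau\downarrow0$ gives $g_0=\Phi/b'$. Integrating over the unit ball shows that $1/b'=\lim a_L/L^2$. This proves (b).
\end{proof}

We can now pass to the limit in \eqref{weak}.

\begin{prp}\label{prp:pde}
Let $\beta=\bc$ and $h=L^{-3}f_L$, where $f\ge0$ is Lipschitz with compact support. Along any sequence $L\to\infty$ with $a_L/L^2\to a$, the functions $\sqrt{\lambda a_L}\,m^h(\lfloor Lx\rfloor)$ are precompact for locally uniform convergence. Every limit $u$ is a bounded nonnegative $C^2$ solution of
\[
-\Delta u+u^3=\sqrt{\lambda a^3}\,f\quad\text{on }\Rd.
\]
\end{prp}

\begin{proof}
By \eqref{dom} and \eqref{lip}, the functions $L\,m^h(\lfloor Lx\rfloor)$ are precompact. Every limit $v$ is Lipschitz and satisfies $0\le v\le C(1+|x|)^{2-d}$. Take $s=L^{-3}$ in \eqref{weak} and divide by $L^{d-1}$. Proposition~\ref{prp:screen}(b) and dominated convergence give $(f',v)=(a\Phi*f',\,f-\lambda v^3)$ for every $f'$. So $v=a\Phi*(f-\lambda v^3)$. Since $f-\lambda v^3$ is Lipschitz, $v$ is $C^2$. Finally, $u=\sqrt{\lambda a}\,v$.
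\end{proof}

\subsection{Proof of the main theorems}\label{ss:proof}
It remains to compare the plus boundary condition with a slowly varying field. Fix a finite $\Lambda\subset\Zd$ and a small $\eta>0$, and write $m^+(x)=\Exp{\sigma_x}^+_\Lambda$. For $S\subset\Lambda$, let $m^{+,S}\le m^+$ be the same magnetization with the inverse temperature lowered to $\bc-\eta$ on the bonds inside $S$. Let $R\le C\eta^{-1/2}$ be given by Proposition~\ref{prp:screen}(a). Iterating \eqref{SL} gives
\begin{equation}\label{decay}
m^{+,S}(x)\le2^{-j}\max_Sm^+\qquad\text{if }x+Q_{jR}\subset S.
\end{equation}

Part (a) of the next lemma trades a change of temperature for a field, as in the extrapolation arguments of \cite{abf,af}. Part (b) is a variant of Simon's inequality \cite{si}.

\begin{lmm}\label{lmm:comp}
\leavevmode
\begin{enumerate}
\item[(a)] There is a constant $C_1$ such that, with $\bar m=2\max_Sm^++C_1\sqrt\eta$ and $h=\eta|J|\bar m\ind_S$,
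\[
m^+\le m^{+,S}+m^h\quad\text{on }\Lambda,
\]
where $m^h$ is the infinite-volume magnetization at $\bc$.
\item[(b)] If $S\subset S'\subset\Lambda$ and $x\in\Lambda$, then
\[
m^{+,S}(x)\le m^{+,S'}(x)+\eta\sum_{u,v}m^{+,S'}(u)\,J_{u,v}\,G(v,x),
\]
where the sum is over the ordered pairs $u,v\in S'$ that are not both in $S$.
\end{enumerate}
\end{lmm}

\begin{proof}
Regard the boundary condition as a finite field on $\Lambda$.

(a) For $s\in[0,1]$, let $m_s$ be the magnetization with plus boundary condition, inverse temperature $\bc-(1-s)\eta$ inside $S$, and additional field $(1-s)h$. Then $m_1=m^+$. By \eqref{ghs} and Griffiths' inequality, $m_0\le m^{+,S}+m^h$. Since $\eta\le\bar m^2/C_1^2$, \eqref{third} gives $m^h\le\bar m/2$ if $C_1$ is large. So $m_0<\bar m$ on $S$. By the GHS inequality,
\[
\partial_sm_s(x)\le\eta\sum_{u\in S}\Exp{\sigma_x;\sigma_u}_s\bigg(\sum_{v\in S}J_{u,v}m_s(v)-|J|\bar m\bigg).
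\]
As long as $m_s<\bar m$ on $S$, every $m_s(x)$ is therefore nonincreasing in $s$. So this condition persists up to $s=1$, and $m_1\le m_0$.

(b) The model for $S$ is obtained from the model for $S'$ by adding new parallel bonds with couplings $\eta J_{u,v}$. Let $\bn$ be a current of the former with $\partial\bn=\{x\}$, and let $\bn'$ be a sourceless current of the latter. Both include ghost bonds, and their weights are normalized by the respective partition functions. Let $Y$ be the cluster of $g$ in $\bn+\bn'$, taken without the new bonds. By the switching lemma, the event $x\in Y$ has weight $m^{+,S'}(x)$.

If $x\notin Y$, follow a path of $\bn$ from $x$ to $g$. It first enters $Y$ through a new bond, from $v\notin Y$ to $u\in Y$. Lowering $\bn$ by one on this bond costs a factor of at most $\eta J_{u,v}$ and does not change $Y$. Now switch the sources $u$ and $g$. This changes the currents only inside $Y$. Afterwards $\partial\bn'=\{u\}$ and $\partial\bn=xv$, and $\bn$ still connects $x$ to $v$ without using $g$. By \eqref{conn}, the weight of such pairs is at most $m^{+,S'}(u)G(v,x)$.
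\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We proved \eqref{lambda} in Lemma~\ref{lmm:const}. Since $a_r\asymp r^2$, it suffices to prove \eqref{main} along sequences with $a_r/r^2\to a\in(0,\infty)$.

\step{Step 1: An a priori bound.}
As in \cite{egps}, we combine the bound on the critical isotherm with near-critical decay to obtain a recursion over scales. Let $\theta_r=\Exp{\sigma_o}^+_r$. Take $\Lambda=V_{2r}$, $S=V_r$ and $\eta=\tau/r^2$, where the constant $\tau$ is so large that $Q_{4R}\subset V_r$ for large $r$. Then $\max_Sm^+\le\theta_r$. By Lemma~\ref{lmm:comp}(a), \eqref{decay}, \eqref{third} and Young's inequality,
\[
\theta_{2r}\le\frac{\theta_r}{16}+C\big(\eta(2\theta_r+C_1\sqrt\eta)\big)^{1/3}\le\frac{\theta_r}4+\frac{C'}r.
\]
Iterating, we obtain
\begin{equation}\label{apriori}
\theta_r\le C/r.
\end{equation}

\step{Step 2: The lower bound.}
From now on, $\Lambda=rD\cap\Zd$. Fix $\delta\in(0,\frac13)$. Choose a smooth compactly supported $v\ge0$ that equals $U_{(1+\delta)D}$ on $\overline D$, and let
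\[
f=(\lambda a^3)^{-1/2}\max\{-\Delta v+v^3,\,0\}.
\]
This function is Lipschitz and vanishes on $\overline D$. So $m^+\ge m^h$ for $h=r^{-3}f_r$, by Griffiths' inequality. By the comparison principle, every limit $u$ in Proposition~\ref{prp:pde} satisfies $u\ge v$. Hence, locally uniformly in $D$,
\begin{equation}\label{low}
\liminf_{r\to\infty}\sqrt{\lambda a_r}\,m^+(\lfloor rx\rfloor)\ge U_{(1+\delta)D}(x).
\end{equation}

\step{Step 3: The upper bound.}
Let $\eta=\tau/r^2$ with $\tau\ge1$ arbitrary, and let
\[
S'=(1-\delta)rD\cap\Zd,\qquad S=S'\setminus(1-2\delta)rD.
\]
By \eqref{apriori}, $m^+\le C_\delta/r$ on $S'$. By \eqref{decay}, for large $r$, we have $m^{+,S'}\le C_\delta e^{-c_\delta\sqrt\tau}/r$ at all sites within range of $(1-2\delta)rD$. These include every $u$ that contributes in Lemma~\ref{lmm:comp}(b). Also $\sum_{v\in\Lambda}G(v,x)\le Cr^2$ for $x\in\Lambda$. The two parts of Lemma~\ref{lmm:comp} therefore give
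\[
m^+\le m^h+\frac{C_\delta\,\tau e^{-c_\delta\sqrt\tau}}r\quad\text{on }(1-2\delta)rD,\qquad\text{where }h\le C_{\delta,\tau}\,r^{-3}\ind_S.
\]

Choose a compactly supported Lipschitz function $f\ge0$, independent of $r$, that vanishes on $(1-3\delta)D$ and satisfies $h\le r^{-3}f_r$. For this $f$, every limit $u$ in Proposition~\ref{prp:pde} is a bounded solution of $\Delta u=u^3$ on $(1-3\delta)D$. So $u\le U_{(1-3\delta)D}$, whatever the value of $\tau$. Letting $r\to\infty$ and then $\tau\to\infty$, we obtain, locally uniformly in $(1-3\delta)D$,
\begin{equation}\label{up}
\limsup_{r\to\infty}\sqrt{\lambda a_r}\,m^+(\lfloor rx\rfloor)\le U_{(1-3\delta)D}(x).
\end{equation}

\step{Step 4: Conclusion.}
By \eqref{scal}, the right-hand sides of \eqref{low} and \eqref{up} tend to $U_D$ locally uniformly as $\delta\downarrow0$. This proves \eqref{main}. The statement about $\Exp{\sigma_o}^+_r$ follows, because $V_r$ lies between the open lattice balls of radii $r$ and $r+1$, and $a_{r+1}\sim a_r$.
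\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nn}]
Both families satisfy \eqref{H}, so we only need to show that $a_r/r^2$ converges. For spread-out models, this is immediate from the convergence of $|x|^{d-2}G(x)$ \cite{s07,s22}.

For the nearest-neighbor model, we use two consequences of reflection positivity \cite[Proposition~5.4 and Corollary~5.5]{ad}. For $\beta<\bc$, the function $k^2\hat G_\beta(ke_1)$ is nondecreasing in $k\in[0,\pi]$. Moreover, for $p$ in a fixed neighborhood of the origin,
\[
\hat G_\beta(\|p\|_1e_1)-C/\beta\le\hat G_\beta(p)\le\hat G_\beta(\|p\|_\infty e_1).
\]
Together they give, for small $p$ and $\|p'\|_\infty\le\|p\|_1$,
\begin{equation}\label{rp}
\|p'\|_\infty^2\,\hat G_\beta(p')\le\|p\|_1^2\big(\hat G_\beta(p)+C/\beta\big).
\end{equation}

Let $\psi$ be a smooth probability density supported in $\{k:\|k-e_1\|_1\le\vep\}$, where $\vep<\frac12$. Put
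\[
I_L=\lim_{\beta\uparrow\bc}L^{-2}\int\psi(k)\,\hat G_\beta(k/L)\,dk=L^{-2}\sum_xG(x)\,\hat\psi(x/L).
\]
Averaging \eqref{rp} gives $(1-\vep)^2I_{L'}\le(1+\vep)^2(I_L+CL^{-2})$ whenever $L'\ge3L$. By Proposition~\ref{prp:screen}(b) and \eqref{H}, $I_L\to a\int\psi(k)|k|^{-2}dk$ along any sequence with $a_L/L^2\to a$. So any two limit points $a,a'$ of $a_L/L^2$ satisfy $(1-\vep)^2a'\le(1+\vep)^2a$. Since $\vep$ is arbitrary, there is only one limit point.
\end{proof}

\end{document}
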